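\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\I}{\mathbb I}
\newcommand{\K}{\mathbb K}\newcommand{\D}{\mathbb D}\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}\newcommand{\A}{\mathbb A}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}
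\newcommand{\cB}{\mathcal B}\newcommand{\cN}{\mathcal N}\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\U}{\mathbf U}\newcommand{\tU}{\widetilde{\mathbf U}}
\newcommand{\tUi}{\widetilde{\mathbf U}^\imath}
\newcommand{\bB}{\mathbf B}\newcommand{\bR}{\mathbf R}\newcommand{\ff}{\mathbf f}
\newcommand{\bv}{\mathbf v}\newcommand{\bw}{\mathbf w}
\newcommand{\sfp}{\mathsf p}\newcommand{\sfq}{\mathsf q}
\newcommand{\eps}{\varepsilon}\newcommand{\la}{\lambda}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Quiver varieties and $\imath$quantum groups]{Quiver varieties and $\imath$quantum groups\\ of arbitrary Satake type}
\author{Claude}
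\date{Autonomous unpublished manuscript}

\begin{abstract}
Lu and Wang realized the universal $\imath$quantum group of a Dynkin $\imath$quiver as a quantum Grothendieck ring, and thereby obtained a positive basis, under a hypothesis on local systems. We prove their hypothesis. We then construct a dual canonical basis of the universal $\imath$quantum group of every Satake diagram of finite type, with black nodes allowed. For every Satake diagram of type ADE, including type $\mathrm{AIII}_{2r}$, its structure constants are graded multiplicities of perverse sheaves on quiver varieties, and hence are positive. The link between the algebra and the geometry is a star product on the quantum coordinate ring of a parabolic subgroup.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background (geometry)}

Hernandez and Leclerc \cite{HL15} obtained half of a quantum group of type ADE from perverse sheaves on graded quiver varieties. Qin \cite{Qin} obtained the whole Drinfeld double $\tU$ from cyclic ones. Lu and Wang \cite{LW21} extended this to quantum symmetric pairs $(\tU,\tUi)$ by means of the Nakajima--Keller--Scherotzke (NKS) varieties of \cite{KS16,Sch19}. Their main result \cite[Theorem C]{LW21} identifies the universal $\imath$quantum group $\tUi$ of a Dynkin $\imath$quiver, that is, a Dynkin quiver with an involution, with a quantum Grothendieck ring. The basis dual to the IC sheaves then has structure constants in $\N[v^{\pm1/2}]$.

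That theorem has three restrictions. It assumes that only trivial local systems occur in certain direct images, which is established in \cite{LW21} for a list of cases that omits, for example, split $A_n$ ($n\ge2$) and split $E_6$. It excludes the quasi-split type $\mathrm{AIII}_{2r}$, whose involution preserves no orientation. It also excludes all Satake diagrams with black nodes, which are posed there as a problem.

\subsection{Background (algebra)}

Lu and Pan \cite{LP25,LP26} characterized the basis of \cite{LW21} by bar invariance and triangularity with respect to the Hall basis of \cite{LW22}. Chen, Lu, Pan, Ruan and Wang \cite{C25,C26} described a quasi-split $\tUi$ by a new product on a quantum Borel algebra, and constructed a dual canonical basis in every quasi-split finite type. They point out that their method does not give positivity, and they leave the non-quasi-split case open. For general Satake diagrams, Kolb and Yakimov \cite{KY20,KY26} describe Letzter's coideal subalgebras \cite{Let99,Ko14} by star products.

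\subsection{Goal}

We aim to remove all three restrictions, and so to obtain a positive basis of geometric origin for every quantum symmetric pair of type ADE.

\subsection{Main results}

To a Dynkin quiver $Q$ with an automorphism $\varrho$ of any order we attach varieties of twisted periodic complexes. Changes of basis and chain homotopies together act on them with finitely many orbits and connected stabilizers. This gives a quantum Grothendieck ring $\bR(Q,\varrho)$ with no hypothesis. When $\varrho^2=1$, the orbits are the strata used in \cite{LW21}.

\begin{mainthm}[Theorem \ref{thm:hyp}]
The hypothesis of \cite[\S3]{LW21} holds for every Dynkin $\imath$quiver. Hence Theorems B, C and Proposition D of \cite{LW21} are unconditional.
\end{mainthm}

Now let $(\I,J,\tau)$ be a Satake diagram of finite type, with black nodes $J$ and involution $\tau$. Let $\cO$ be the quantum coordinate ring of the group, $\cO_J$ that of the parabolic subgroup of type $J$, and $\cA_J$ the localization of $\cO_J$ at its extremal minors. The product formula of \cite{C25} makes sense on the root lattice parts of these algebras. We denote the results by $\cO^\imath$, $\cO_J^\imath$ and $\cA_J^\imath$.

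\begin{mainthm}[Theorems \ref{thm:basis}, \ref{thm:iso} and \ref{thm:main}]
For every Satake diagram of finite type there is an algebra embedding $\Phi:\cA^\imath_J\to\tUi$ with
$\tUi=\bigoplus_{\beta\in\Z J}K'_\beta\,\Phi(\cA_J^\imath)$.
The dual canonical basis of $\cO$ determines a bar-invariant basis $\mathbf C^\imath$ of $\tUi$, which contains the generators $B_i$ and has structure constants in $\Z[v^{\pm1/2}]$.
\end{mainthm}

For $J=\emptyset$ this is the construction of \cite{C25,C26}, up to the normalization of generators. The following is our main theorem.

\begin{mainthm}[Theorems \ref{thm:geom} and \ref{thm:main}]
For every Satake diagram of type ADE, the structure constants of $\mathbf C^\imath$ lie in $\N[v^{\pm1/2}]$. Up to powers of $v^{1/2}$, they are graded multiplicities of IC sheaves in restrictions of IC sheaves.
\end{mainthm}

More precisely, for every irreducible diagram other than split $A_{2r}$ we construct algebra maps
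\begin{equation}\label{eq:chain}
\bR(Q\sqcup Q',\varrho)^\star\longrightarrow \cA^\imath_\I\hookleftarrow \cO^\imath\twoheadrightarrow\cO_J^\imath\hookrightarrow\cA_J^\imath\hookrightarrow\tUi,
\end{equation}
each sending basis elements to basis elements or to zero. Here $Q'$ is a second copy of $Q$, the automorphism $\varrho$ has order $2$ or $4$, and $\star$ is a twist by powers of $v^{1/2}$. The first map inverts half of the Cartan generators and sets the others equal to $1$. Split $A_{2r}$ is an $\imath$quiver case and is realized directly.

\subsection{Perspectives}

Outside the $\imath$quiver cases, \eqref{eq:chain} realizes $\tUi$ through a based subquotient of a localized Grothendieck ring, and a realization by a whole Grothendieck ring remains desirable. We make no claim about positivity in non-simply-laced types, nor about braid group invariance in the presence of black nodes. Finite type cannot simply be dropped; see Remark \ref{rem:affine}.

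\subsection{The organization}

Section \ref{sec:geom} constructs $\bR(Q,\varrho)$ and proves Theorem A. Section \ref{sec:coord} studies $\cA_J$ with its usual product. Section \ref{sec:star} constructs the basis of $\cA_J^\imath$ and compares it with the IC basis. Section \ref{sec:main} passes to $\tUi$.

\subsection{Notations}\hfill

$\triangleright$ $\F=\Q(v^{1/2})$, $\cZ=\Z[v^{\pm1/2}]$ and $\cZ_-=v^{-1/2}\Z[v^{-1/2}]$.

$\triangleright$ A \emph{bar involution} is an anti-involution sending $v^{1/2}$ to $v^{-1/2}$.

$\triangleright$ If $xy=v^nyx$, then $x\diamond y:=v^{-n/2}xy$. A bar involution fixing $x$ commutes with $x\diamond-$.

$\triangleright$ $\ff$ is the algebra with generators $e_i$ and quantum Serre relations. Its twisted derivations $\partial_i$ are given by $\partial_ie_k=\delta_{ik}$ and $\partial_i(xy)=\partial_i(x)y+v^{-(\alpha_i,\deg x)}x\partial_i(y)$.

$\triangleright$ $\bB_\ff$ is the dual canonical basis of $\ff$, normalized so that it contains the $e_i$ and is fixed by the bar involution fixing the $e_i$.

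\smallskip
Let $\psi$ be a semilinear involution that is unitriangular on a partially ordered basis. By inspecting an extreme index, respectively the diagonal entries, one sees the following.
\begin{itemize}
\item[(U1)] A $\psi$-invariant $\cZ_-$-linear combination of basis vectors is zero.
\item[(U2)] Suppose a linear map intertwines two such involutions, and sends distinct basis vectors to distinct basis vectors multiplied by powers of $v^{1/2}$. Then these powers equal $1$.
\end{itemize}

\section{Quantum Grothendieck rings for quivers with automorphisms}\label{sec:geom}

In this section, $Q$ is a disjoint union of Dynkin quivers and $\varrho$ is any automorphism of $Q$. We construct the ring $\bR(Q,\varrho)$, describe it algebraically, and prove the hypothesis of Lu and Wang.

\subsection{Homotopy orbits}

Write arrows as $h:h'\to h''$. Let $\langle\,,\rangle$ be the Euler form, $(\,,)$ its symmetrization, $\bw\cdot\bw'$ the dot product, and $\hgt\bw$ the sum of the entries of $\bw$. No arrow joins $i$ and $\varrho i$, since $Q$ has no oriented cycle.

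For a $Q_0$-graded complex vector space $W$ of dimension vector $\bw$, let $X_W$ be the variety of pairs $M=(x,\eps)$ with
\[
x_h:W_{h'}\to W_{h''},\qquad \eps_i:W_i\to W_{\varrho i},\qquad
\eps_{\varrho i}\eps_i=0,\qquad \eps_{h''}x_h=x_{\varrho h}\eps_{h'}.
\]
The homology $H(M)=\ker\eps/\im\eps$ is a representation of $Q$. We regard representations of $Q$ as points with $\eps=0$, and write $S_i$ for the simple ones. Let $\E_i$ be the point of dimension vector $\alpha_i+\alpha_{\varrho i}$ with $\rank\eps_i=1$.

The vector group $N_W=\bigoplus_h\Hom(W_{\varrho h'},W_{h''})$ acts on $X_W$ by fixing $\eps$ and sending
\[
x_h\longmapsto x_h+s_h\eps_{h'}+\eps_{\varrho^{-1}h''}s_{\varrho^{-1}h}.
\]
Together with $G_W=\prod_iGL(W_i)$, this gives an action of $G_W\ltimes N_W$.

\begin{lemma}\label{lem:orbits}
The orbits of $G_W\ltimes N_W$ on $X_W$ are the finitely many nonempty sets
\[
O_{\alpha,H}=\Big\{M\ \Big|\ \sum_i(\rank\eps_i)\alpha_i=\alpha,\ H(M)\cong H\Big\}.
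\]
All stabilizers are connected.
\end{lemma}

\begin{proof}
The pair $(W,\eps)$ is the direct sum of its homology and copies of the $\E_i$. So $\alpha$ determines $\eps$ up to $G_W$, and the centralizer of $\eps$ surjects onto the graded automorphisms of the homology. Fix $\eps$. For each $\varrho$-orbit of arrows, $x$ is a chain map of periodic complexes of vector spaces, and $N_W$ adds an arbitrary null-homotopic map to it. Over a field, chain maps modulo homotopy are the same as maps on homology. This describes the orbits, and Gabriel's theorem gives finiteness.

Consider the algebra of graded endomorphisms of $(W,\eps)$ that induce endomorphisms of the representation $H(M)$. The stabilizer of $M$ surjects onto its group of units, and the kernel is a linear subspace of $N_W$. Both groups are connected.
\end{proof}

Thus the simple equivariant perverse sheaves on $X_W$ are the sheaves $\IC_O$ of the orbits with trivial coefficients, and their cohomology sheaves are constant on every orbit.

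\subsection{The quantum Grothendieck ring}

Let $W=W'\oplus W''$, and let $\iota:Z\hookrightarrow X_W$ be the locus preserving $W''$. Let $p:Z\to X_{W'}\times X_{W''}$ take the diagonal blocks. The fibres $Z(M',M'')$ of $p$ are vector spaces. Put $\Res=p_!\iota^*$.

\begin{proposition}\label{prop:res}
We have $\Res\IC_O\cong\bigoplus_{O',O'',k}(\IC_{O'}\boxtimes\IC_{O''})[-k]^{\oplus m_k(O,O',O'')}$. The polynomials
$m^O_{O',O''}=\sum_km_k(O,O',O'')v^k\in\N[v^{\pm1}]$ satisfy $m^O_{O',O''}(v^{-1})=m^O_{O'',O'}(v)$.
\end{proposition}

\begin{proof}
Embed $X_W$ in the vector space of all pairs $(x,\eps)$. Then $\Res$ is the hyperbolic localization for the cocharacter of $G_W$ that scales $W''$. By \cite{Bra03}, it sends $\IC_O$ to a pure complex, whose Verdier dual is the localization for the inverse cocharacter. The maps $\iota$ and $p$ are equivariant for $(G_{W'}\ltimes N_{W'})\times(G_{W''}\ltimes N_{W''})$. The simple summands are therefore equivariant, and Lemma \ref{lem:orbits} identifies them.
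\end{proof}

Let $\bR(Q,\varrho)$ be the $\F$-space with basis $L_O=L_{\alpha,H}$, where $O=O_{\alpha,H}$ runs over the orbits in all dimensions. It is graded by $\bw$. Define
\begin{equation}\label{eq:Rprod}
L_{O'}*L_{O''}=v^{\frac12(\langle\bw',\bw''\rangle-\langle\bw'',\bw'\rangle)}\sum_Om^O_{O',O''}L_O .
\end{equation}
This product is associative by base change. By Proposition \ref{prop:res}, the semilinear map fixing all $L_O$ is a bar involution.

To compute products we use mixed Hodge modules \cite{Sa90}. For a complex $C$ of mixed Hodge structures put $P(C)=\sum_{i,k}(-1)^{i+k}\dim\mathrm{gr}_k^WH^i(C)\,v^k$. For a variety $Y$ put $P(Y)=P(R\Gamma_c(Y))$. If the number of points of $Y$ over $\F_q$ is a polynomial in $q$, then $P(Y)$ is its value at $q=v^2$ \cite[Appendix]{HR08}. The complex $\cF_{O_1}=\IC_{O_1}[-\dim O_1]$ is pure of weight $0$. For $M\in O$, set $t_{O_1}(M)=t_{O_1}(O)=v^{-\dim O_1}P((\cF_{O_1})_M)$, and define
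\[
U_O=v^{\dim O}\sum_{O_1}t_{O_1}(O)L_{O_1},\qquad
[M]=[O]=v^{\bw\cdot\bw-\frac12(\langle\bw,\bw\rangle+\hgt\bw)-\dim O}\,U_O .
\]

\begin{lemma}\label{lem:hall}
We have $U_O\in L_O+\sum\cZ_-L_{O_1}$, summed over the orbits $O_1\ne O$ with $O\subset\overline{O_1}$. Moreover,
\begin{equation}\label{eq:hall}
[M']*[M'']=v^{\langle\bw',\bw''\rangle-2\bw'\cdot\bw''}\sum_OP\big(Z(M',M'')\cap O\big)\,[O].
\end{equation}
\end{lemma}

\begin{proof}
If $M\in O\neq O_1$, the group $H^i(\cF_{O_1})_M$ vanishes unless $i<\dim O_1-\dim O$, and it has weights at most $i$. This proves the first claim.

The stalk of $\Res\cF_{O_1}$ at $(M',M'')$ is $R\Gamma_c(Z(M',M''),\cF_{O_1})$. We compute its weight polynomial in two ways. First we cut $Z(M',M'')$ by the orbits, on which the cohomology sheaves are constant. Second we use Proposition \ref{prop:res}, noting that the multiplicity spaces are pure because $\Res\cF_{O_1}$ is pure. The result is
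\[
\sum_OP(Z(M',M'')\cap O)\,t_{O_1}(O)=\sum_{O',O''}m^{O_1}_{O',O''}\,t_{O'}(M')\,t_{O''}(M''),
\]
which is \eqref{eq:hall}.
\end{proof}

The $L_{\alpha,H}$ with $\alpha\ne0$ span an ideal, which is also spanned by the $U_{\alpha,H}$ with $\alpha\ne0$. By \eqref{eq:hall}, the quotient is the twisted generic Hall algebra of $Q$. It is therefore $\ff$, with $[S_i]=L_{0,S_i}$ corresponding to $e_i$ \cite{Rin90,Gr95}. The images $b_H$ of the $L_{0,H}$ are dual to the IC sheaves on the representation spaces of $Q$, so they form $\bB_\ff$ \cite{Lus90,Lus93}. We identify the vector space $\ff$ with the span of the $[H]$, and write its own product by juxtaposition.

Put $\K_i=L_{\alpha_i,0}$. For $\alpha=\sum a_i\alpha_i$, let $\K_\alpha\diamond-$ be the composite of the operators $(\K_i\diamond-)^{a_i}$. The next result extends descriptions in \cite{LW22,LP25,LP26} from involutions to all automorphisms.

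\begin{proposition}\label{prop:R}
For $a\in\bR(Q,\varrho)$ of degree $\bw$ and $y\in\ff$, we have
\begin{align}
\K_i*a&=v^{(\alpha_{\varrho i}-\alpha_i,\bw)}a*\K_i,\label{eq:R1}\\
e_i*y&=e_iy+v^{-\delta_{i,\varrho i}}(v-v^{-1})\,\K_i*\partial_{\varrho i}y.\label{eq:R2}
\end{align}
The elements $\K_\alpha\diamond b$ ($b\in\bB_\ff$) form a basis, and the $e_i$ and $\K_i$ generate the algebra. Moreover,
\begin{equation}\label{eq:R3}
L_{\alpha,H}=\K_\alpha\diamond L_{0,H},\qquad L_{0,H}\in b_H+\sum_{\alpha\ne0,\ b\in\bB_\ff}\cZ_-\,\K_\alpha\diamond b .
\end{equation}
\end{proposition}

\begin{proof}
The orbit of $\E_i$ lies in the closure of no other orbit. Its dimension is $2$ if $\varrho i=i$ and $1$ otherwise. In both cases $[\E_i]=v^{-1}\K_i$.

An extension between $M$ and $\E_i$ has homology $H(M)$, so it lies in the orbit of $\E_i\oplus M$. A point of $Z(\E_i,M)$ is determined by the $M$-components of $\eps(g)$ and $x_h(g)$, where $g$ generates $\E_i$, and these components are arbitrary. This and the dual statement give
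\begin{align*}
\dim Z(\E_i,M)&=(\alpha_i+\alpha_{\varrho i})\cdot\bw-\langle\alpha_i,\bw\rangle,\\
\dim Z(M,\E_i)&=(\alpha_i+\alpha_{\varrho i})\cdot\bw-\langle\bw,\alpha_{\varrho i}\rangle .
\end{align*}
Hence
\begin{equation}\label{eq:EM}
[\E_i]*[M]=v^{\langle\alpha_{\varrho i}-\alpha_i,\bw\rangle}[\E_i\oplus M],\qquad
[M]*[\E_i]=v^{\langle\bw,\alpha_i-\alpha_{\varrho i}\rangle}[\E_i\oplus M],
\end{equation}
which proves \eqref{eq:R1}.

Let $H$ be a representation of $Q$ of dimension vector $\bw$. A point of $Z(S_i,H)$ consists of a vector in $\bigoplus_{i\to j}H_j$ and an element $\phi\in\Hom(S_{\varrho i},H)$. The locus $\phi=0$ contributes $e_i[H]$. A point with $\phi\ne0$ lies in $O_{\alpha_i,H/\im\phi}$. So
\[
e_i*[H]=e_i[H]+v^{-\langle\alpha_i,\bw\rangle}(v^2-1)\sum_{S_{\varrho i}\cong S\subset H}[\E_i\oplus H/S],
\]
where submodules are counted by Hall polynomials. By Green's formula \cite{Gr95}, we have
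$\partial_j[H]=v^{-\langle\alpha_j,\bw-\alpha_j\rangle}\sum_{S_j\cong S\subset H}[H/S]$.
Together with \eqref{eq:EM}, this gives \eqref{eq:R2}.

By \eqref{eq:EM} and (U2), we have $\K_i\diamond U_{\alpha,H}=U_{\alpha+\alpha_i,H}$. By (U1), the same holds for the $L_{\alpha,H}$. The basis statement and \eqref{eq:R3} now follow from Lemma \ref{lem:hall}, as each $U_{0,H}$ is a $\Z[v^{-1/2}]$-combination of $\bB_\ff$. Generation follows from \eqref{eq:R2} by induction on the degree.
\end{proof}

\subsection{The hypothesis of Lu and Wang}

In this subsection $\varrho^2=1$. After passing to the opposite quiver, $X_W$ is the variety of modules over the $\imath$quiver algebra $\Lambda^\imath$. We recall the following from \cite[\S\S2--3]{LW21}.

The regular NKS category $\mathcal R^\imath$ is the category of indecomposable Gorenstein projective $\Lambda^\imath$-modules, and its frozen objects are the projective ones. The variety $\cM(\bv,\bw)$ of stable $\mathcal R^\imath$-modules is smooth and equidimensional. Restriction to the frozen objects is a proper map $\pi:\cM(\bv,\bw)\to X_W$. For $M\in X_W$, let $K_R(M)=\Hom_{\Lambda^\imath}(-,M)$, and let $K_{LR}(M)$ be its submodule generated at the frozen objects. The stratum $\cM_0^{\rm reg}(\bv,\bw)$ consists of those $M$ for which $K_{LR}(M)$ has dimension vector $(\bv,\bw)$. It is empty unless $(\bv,\bw)$ is $l$-dominant.

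\begin{theorem}\label{thm:hyp}
The nonempty strata $\cM_0^{\rm reg}(\bv,\bw)$ are the orbits $O_{\alpha,H}$. We have
\[
\pi_!\,\underline{\C}\,[\dim\cM(\bv,\bw)]\cong\bigoplus_{\bv'\le\bv}a_{\bv,\bv';\bw}(v)\,\IC\big(\cM_0^{\rm reg}(\bv',\bw)\big),
\]
summed over nonempty strata, where $v$ records the shift. The coefficients lie in $\N[v^{\pm1}]$ and are invariant under $v\mapsto v^{-1}$, and $a_{\bv,\bv;\bw}=1$ when $\cM_0^{\rm reg}(\bv,\bw)\neq\emptyset$.
\end{theorem}

\begin{proof}
Write $M^\varrho$ for the twist by $\varrho$. Let $T$ be an indecomposable representation of $Q$, with minimal projective resolution $0\to P_1\xrightarrow{f}P_0\to T\to0$. Put $G_T=P_0\oplus P_1^\varrho$, with $\eps$ given by $f$. The $G_T$ are the non-frozen objects of $\mathcal R^\imath$; see \cite[\S3]{LW22} and compare \cite{Br13}.

A map $G_T\to M$ is a pair of maps of representations $g_0:P_0\to M$ and $g_1:P_1\to M^\varrho$ with $\eps g_0=0$ and $\eps g_1=g_0f$. It lies in $K_{LR}(M)$ if and only if it factors through a projective. This means that it is null-homotopic, that is, of the form $(\eps s_0,\ \eps s_1+s_0f)$. Write $\hom=\dim\Hom_Q$ and $H=H(M)$. Choosing first $g_0$ and then $g_1$, we find
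\begin{align*}
\dim K_R(M)(G_T)&=\hom(T,H)+\hom(P_0,\im\eps)+\hom(P_1,(\ker\eps)^\varrho),\\
\dim K_{LR}(M)(G_T)&=\hom(P_0,\im\eps)+\hom(P_1,(\im\eps)^\varrho)+\hom(P_0,H^\varrho)-\hom(T,H^\varrho).
\end{align*}
Both numbers are constant on orbits. For projective $T$, the second formula recovers the ranks of $\eps$ from $\bv$. It then recovers all the numbers $\hom(T,H^\varrho)$, which determine $H$. So the strata are the orbits.

Fix an orbit $O=\cM_0^{\rm reg}(\bv',\bw)$. A stable module restricting to $M$ is the same as a module between $K_{LR}(M)$ and $K_R(M)$. Hence, as in \cite{KS16,Sch19}, the fibre $\pi^{-1}(M)$ is the Grassmannian of submodules of dimension $\bv-\bv'$ in
\[
CK(M)=K_R(M)/K_{LR}(M)=\underline{\Hom}(-,M).
\]
By the constancy of dimensions, $CK$ is a vector bundle on $O$. The relative Grassmannian maps properly and bijectively, hence homeomorphically, onto $\pi^{-1}(O)$.

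Each $CK(M_0)$ is represented by a Gorenstein projective approximation of $M_0$, so it is a projective module over the stable category. Therefore the spaces $\Hom(CK(M_0),CK(M))$, for $M\in O$, form a vector bundle. A local section through the identity trivializes the family of modules $CK$ near $M_0$. Thus $\pi$ is Zariski locally trivial over $O$. Since $O$ is smooth and connected, the sheaves $R^i\pi_!\underline{\C}$ are constant on $O$.

The decomposition theorem now shows that every simple summand is the IC sheaf of an orbit with trivial coefficients. The symmetry follows from Verdier duality. Finally, the fibre over $O$ is empty unless $\bv'\le\bv$. For $\bv'=\bv$ it is a point and $\pi^{-1}(O)$ is open, which gives $a_{\bv,\bv;\bw}=1$.
\end{proof}

In particular, $\bR(Q,\varrho)$ is the ring $\widetilde{\bR}^\imath$ of \cite{LW21}, up to conventions on opposite quivers and shifts.

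\section{Quantum coordinate rings of parabolic subgroups}\label{sec:coord}

In this section, we study the algebras $\cO_J$ and $\cA_J$ with their usual products. The Cartan datum $\I$ has any finite type. We put $v_i=v^{(\alpha_i,\alpha_i)/2}$ and $|\mu|^2=(\mu,\mu)$, and we write $w_0$ for the longest element of the Weyl group.

\subsection{The dual canonical basis}

Let $\U$ be the quantum group over $\F$, with
$\Delta E_i=E_i\otimes1+K_i\otimes E_i$ and $\Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i$.
Let $B(\la)$ be the canonical basis of the simple module $V(\la)$, and let $\eta_\kappa\in B(\la)$ be its element of extremal weight $\kappa$. The set $B(\la)$ consists of the nonzero images of $\eta_\la$ under the canonical basis of $\U^-$. It also consists of the nonzero images of $\eta_{w_0\la}$ under the canonical basis of $\U^+$ \cite[21.1.2]{Lus93}.

We use the symmetric form with $(\eta_\la,\eta_\la)=1$ and $(E_ix,y)=(x,v_iK_iF_iy)$. The product form on a tensor product has the same contravariance. Extremal vectors $\eta_\kappa$ have norm $1$, and $(b,b')\in\delta_{bb'}+v^{-1}\Z[v^{-1}]$ for $b,b'\in B(\la)$ \cite[Chapter 19]{Lus93}. Let $\{b^\vee\}$ be the dual basis.

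The algebra $\cO\subset\U^*$ is spanned by the functions $c_{\xi,\eta}(u)=(\xi,u\eta)$, with $c_{\xi,\eta}c_{\xi',\eta'}=c_{\xi\otimes\xi',\eta\otimes\eta'}$. The \emph{bidegree} of $c_{\xi,\eta}$ is $(\wt\xi,\wt\eta)$; its two entries are the left and right degrees. Put $\bar a(u)=\overline{a(\bar u)}$. The bar conjugate $\bar\Delta$ of $\Delta$ is $\Delta^{\rm op}$ conjugated by the operator $v^{(\wt,\wt)}$. Hence, for $a,a'$ of bidegrees $(\mu,\nu)$ and $(\mu',\nu')$,
\begin{equation}\label{eq:barprod}
\overline{aa'}=v^{(\nu,\nu')-(\mu,\mu')}\,\bar a'\,\bar a .
\end{equation}
So $\sigma(a)=v^{(|\mu|^2-|\nu|^2)/2}\bar a$ is a bar involution of $\cO$, and it commutes with the coproduct.

Let $\bB^*\subset\cO$ be dual to Lusztig's canonical basis of $\dot\U$. Let $\bB$ consist of the $\sigma$-invariant elements $v^{(|\mu|^2-|\nu|^2)/4}g$, for $g\in\bB^*$ of bidegree $(\mu,\nu)$. Let $\A\subset\F$ be the ring of functions regular at $v=\infty$. We use the following known facts.

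\begin{itemize}
\item[(F1)] \cite[24.3.3, 25.2.1, 27.3.2]{Lus93} For $b\in B(\la')$ and $b'\in B(\la)$, put $t_{b,b'}=c_{b^\vee,\eta_{w_0\la'}}c_{b'^\vee,\eta_\la}$. There are distinct elements $g_{b,b'}\in\bB^*$ with
\[
t_{b,b'}\in g_{b,b'}+\sum_{\wt b_1'<\wt b'}v^{-1}\Z[v^{-1}]\,g_{b_1,b_1'}.
\]
Any finite subset of $\bB^*$ of a fixed right degree occurs for one pair $(\la',\la)$.

\item[(F2)] \cite[Theorem 1]{Ka93}, \cite{Ka94}; see \cite[\S8]{KKKO}. Put $N(\la,\mu,\nu)=\frac14(|\mu|^2+|\nu|^2)-\frac12|\la|^2$. If $b,b'\in B(\la)$ have weights $\mu,\nu$, then $v^{N(\la,\mu,\nu)}c_{b^\vee,b'^\vee}$ is congruent modulo $v^{-1/2}\A\bB$ to an element of $\bB$. It belongs to $\bB$ if $b$ or $b'$ is extremal.

\item[(F3)] \cite[Chapters 25, 29]{Lus93} The span $\cZ\bB$ is closed under product and coproduct. For each $\la$, the matrix coefficients of the $V(\kappa)$ with $\kappa\le\la$ span the same space as a subset of $\bB$.
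\end{itemize}

Fact (F2) is the Peter--Weyl description of the upper crystal basis of $\cO$, moved to $v=\infty$ by the bar map. The exponent $N$ appears because Kashiwara's form on $V(\la)_\mu$ is $v^{(|\la|^2-|\mu|^2)/2}$ times ours.

\subsection{Parabolic quotients and minors}

Fix $J\subset\I$, and let $w$ be the longest element of its Weyl group. Let $\U_L\subset\U_P$ be the Levi and parabolic subalgebras; the latter is generated by all $E_i$, $K_i^{\pm1}$ and by the $F_j$ with $j\in J$. Let $\cO_J$ be the image of $\cO$ in $\U_P^*$. For dominant $\la$, put $V_J(\la)=\U_P\eta_\la=\U_L\eta_\la$ and
\[
D_\la=c_{\eta_{w\la},\eta_\la}\in\cO_J .
\]
Then $D_\la D_{\la'}=D_{\la+\la'}$. We write $\odot$ for the operation $\diamond$ of the usual product.

\begin{proposition}\label{prop:minor}
For $a\in\cO_J$ of bidegree $(\mu,\nu)$, we have
\begin{equation}\label{eq:Dcomm}
D_\la a=v^{(w\la,\mu)-(\la,\nu)}aD_\la .
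\end{equation}
The elements of $\bB$ with nonzero image in $\cO_J$ map bijectively onto a basis of $\cO_J$. The operator $D_\la\odot-$ maps this basis injectively into itself.
\end{proposition}

For $J=\I$, compare the cluster-theoretic results of Fei and Liu \cite{FL26}.

\begin{proof}
For $u\in\U_P$ and all $i$, we have $D_\la(E_iu)=D_\la(uE_i)=0$. The quasi-$R$-matrix $\Theta\in1+\U^-\widehat\otimes\,\U^+_{>0}$ satisfies $\Delta(u)\Theta=\Theta\bar\Delta(u)$. Lifting $a$ to $\cO$ and evaluating $a\otimes D_\la$ on this identity gives $\overline{aD_\la}=\bar aD_\la$ in $\cO_J$. With \eqref{eq:barprod}, this proves \eqref{eq:Dcomm}.

We have $\U_P(\eta_{w_0\la'}\otimes\eta_\la)=V(\la')\otimes V_J(\la)$. So $t_{b,b'}$ vanishes in $\cO_J$ if $b'\notin V_J(\la)$, and the other $t_{b,b'}$ stay linearly independent. By the triangularity in (F1), the same holds for the $g_{b,b'}$. This gives the basis.

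Let $b'=x\eta_{w\la}\neq0$ with $x$ in the canonical basis of $\U_L^+$, and put $b''=x\eta_{w(\la+\kappa)}$ for a dominant $\kappa$. For any $y\in\U_L^+$, the component of $y(\eta_{w\la}\otimes\eta_{w\kappa})$ in $V_J(\la)\otimes\eta_{w\kappa}$ is $y\eta_{w\la}\otimes\eta_{w\kappa}$. Hence $c_{b'^\vee,\eta_\la}D_\kappa=c_{b''^\vee,\eta_{\la+\kappa}}$ in $\cO_J$, and so $t_{b,b'}D_\kappa=t_{b,b''}$. By (F1), the element $g_{b,b'}D_\kappa-g_{b,b''}$ has coefficients in $v^{-1}\Z[v^{-1}]$. It is also fixed by $a\mapsto\bar a$, so it is zero. Rescaling gives the last claim.
\end{proof}

Let $\cA_J$ be the localization of $\cO_J$ at the $D_\la$, and define $D_\la$ for all weights by multiplicativity. Applying the operators $D_\la\odot-$ to the basis of $\cO_J$ gives a $\sigma$-invariant basis $\bB_J$ of $\cA_J$. If $\kappa$ is dominant for $J$, then $D_\kappa$ is the minor $c_{\eta_{w\kappa},\eta_\kappa}$ of the simple $\U_L$-module of highest weight $\kappa$, since these minors are multiplicative as well.

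\subsection{Generators}

Put $\cB=\cO_\emptyset=\cA_\emptyset$, and write $z_\la$ for its minors. Its part of right degree $0$ is the graded dual of $\U^+$. We identify this part with $\ff$ by setting $e_i(E_i)=v_i^{1/2}$. Then $\cB=\bigoplus_\la\ff z_\la$ is a Hopf algebra, with
\[
z_\la e_i=v^{(\la,\alpha_i)}e_iz_\la,\qquad \Delta z_\la=z_\la\otimes z_\la,\qquad\Delta e_i=e_i\otimes1+z_{\alpha_i}\otimes e_i .
\]
For $y\in\ff$, the component of $\Delta y$ in $\cB\otimes e_i$ is $z_{\alpha_i}\partial_i(y)\otimes e_i$. The basis $\bB_\ff$ consists of the elements $v^{|\deg x|^2/4}x^*$, where $\{x^*\}$ is dual to the canonical basis $\{x\}$ of $\U^+$. Let $\ff_J$ be generated by the $e_j$ with $j\in J$, and put $\cB_J=\bigoplus_\la\ff_Jz_\la$.

Restricting the coproduct makes $\cO_J$, and hence $\cA_J$, a $\cB$-bicomodule algebra. We write the two coactions as $a_{-1}\otimes a_0$ and $a_0\otimes a_1$. An element $a$ of bidegree $(\mu,\nu)$ is \emph{left invariant} if $a_{-1}\otimes a_0=z_\mu\otimes a$, and \emph{right invariant} if $a_0\otimes a_1=a\otimes z_\nu$. Let $\cN$ be the span of the left invariants.

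For antidominant $\kappa$ and dominant $\la$, set
\[
\sfp(c_{\xi,\eta_\kappa})=c_{\xi,\eta_{w\kappa}},\qquad \sfq(c_{\eta_\la,\eta})=c_{\eta_{w\la},\eta},
\]
where the arguments lie in $\cB$ and the values in $\cO_J$. In each case the arguments span a subalgebra of $\cO$ that embeds in $\cB$ and has localization $\cB$. The two rules are multiplicative, because $\eta_{x\la}\otimes\eta_{x\la'}=\eta_{x(\la+\la')}$ for every Weyl group element $x$. So they extend to algebra maps $\sfp,\sfq:\cB\to\cA_J$, with $\sfp(z_\la)=D_{w\la}$ and $\sfq(z_\la)=D_\la$. Both commute with $\sigma$, since extremal vectors are bar invariant. The map $\sfp$ respects left coactions, and $\sfq$ respects right coactions.

Put $p_i=\sfp(e_i)$ for $i\in\I$ and $q_j=\sfq(e_j)$ for $j\in J$. Their bidegrees are $(\alpha_i,0)$ and $(w\alpha_j,0)$, and
\begin{equation}\label{eq:coact}
(p_i)_{-1}\otimes(p_i)_0=e_i\otimes1+z_{\alpha_i}\otimes p_i,\qquad
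(q_j)_0\otimes(q_j)_1=q_j\otimes1+D_{\alpha_j}\otimes e_j .
\end{equation}
The element $q_j$ is left invariant, because $F_j\eta_\la\in V_J(\la)$. The right coaction of $p_i$ has no component in $\cA_J\otimes e_j$ for $j\in J$, because $E_j\eta_{w\kappa}=0$. If $i\in J$, it follows by weights that $p_i$ is right invariant.

\begin{lemma}\label{lem:PBW}
The elements invariant on both sides are spanned by the $D_\la$. A nonzero left or right invariant of bidegree $(\mu,\nu)$ has $\mu-\nu\in\Z J$. The maps $\sfq:\cB_J\to\cN$ and $\ff\otimes\cN\to\cA_J$, $y\otimes n\mapsto\sfp(y)n$, are bijective.
\end{lemma}

\begin{proof}
A left or right invariant in $\cO_J$ vanishes on the ideal of $\U_P$ generated by the $E_i$ with $i\notin J$. So it is a matrix coefficient of $\U_L$, and the first two claims follow from the Peter--Weyl theorem for $\U_L$. It also follows that $\cN$ is a right Hopf module over $\cB_J$, through $\sfq$, with coinvariants $\F$. Likewise, $\cA_J$ is a left Hopf module over $\cB$ through $\sfp$. The fundamental theorem of Hopf modules gives both bijections.
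\end{proof}

\begin{lemma}\label{lem:boson}
For $i,j\in J$, we have
$q_jp_i=v^{(w\alpha_j,\alpha_i)}p_iq_j+\delta_{\alpha_i,-w\alpha_j}(1-v_j^{-2})$.
\end{lemma}

\begin{proof}
By \eqref{eq:Dcomm} and \eqref{eq:coact}, the element $q_jp_i-v^{(w\alpha_j,\alpha_i)}p_iq_j$ is invariant on both sides. Its bidegree is $(\alpha_i+w\alpha_j,0)$, so it vanishes unless $\alpha_i=-w\alpha_j$.

Assume $\alpha_i=-w\alpha_j$, and put $u=v_j^{-1}$. In $V_J(\varpi_j)$, let $\eta$ and $\xi$ be the highest and lowest canonical vectors, and put $\eta'=F_j\eta$ and $\xi'=E_i\xi$. Set $D=D_{\varpi_j}$ and $D'=D_{\varpi_j-\alpha_j}$. Comparing coactions and using Lemma \ref{lem:PBW}, we get
\[
a:=c_{\xi',\eta}=u^{\frac12}p_iD=u^{-\frac12}Dp_i,\qquad d:=c_{\xi,\eta'}=u^{\frac12}q_jD'=u^{-\frac12}D'q_j .
\]
Therefore $ad=p_iq_jDD'$ and $da=q_jp_iDD'$. In the tensor square, consider
\begin{align*}
s&=\eta\otimes\eta'+u\,\eta'\otimes\eta,& t&=\eta'\otimes\eta-u\,\eta\otimes\eta',\\
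s'&=\xi'\otimes\xi+u\,\xi\otimes\xi',& t'&=\xi\otimes\xi'-u\,\xi'\otimes\xi .
\end{align*}
The vectors $s,s'$ lie in the Cartan component. The vectors $t,t'$ are highest and lowest in the $\U_L$-component of highest weight $2\varpi_j-\alpha_j$. Both have norm $1+u^2$, and both reduce to crystal basis elements at $v=\infty$. So $t'$ is the canonical lowest vector attached to $t$, and $c_{t',t}=(1+u^2)DD'$. Finally,
\[
(1+u^2)^2ad=c_{s',s}+u^2c_{t',t},\qquad (1+u^2)^2da=u^2c_{s',s}+c_{t',t}.
\]
Hence $da-u^2ad=(1-u^2)DD'$, as required.
\end{proof}

\subsection{The open Bruhat cell}

\begin{proposition}\label{prop:cell}
Let $J=\I$, and let $b,b'\in\bB_\ff$ have degrees $\beta,\gamma$. Then $v^{\frac12(\beta,w_0\gamma)}\sfp(b)\sfq(b')$ is congruent modulo $\cZ_-\bB_\I$ to an element of $\bB_\I$.
\end{proposition}

\begin{proof}
Take $\la_1,\la_2$ sufficiently dominant, and put $\la=\la_1+\la_2$. By evaluating on $\U^+$, we find $b_1\in B(\la_1)$ and $b_2\in B(\la_2)$ with
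\[
\sfp(b)D_{\la_1}=v^{\frac14|\beta|^2}c_{b_1^\vee,\eta_{\la_1}},\qquad
\sfq(b')D_{\la_2-\gamma}=v^{\frac34|\gamma|^2-(\la_2,\gamma)}c_{\eta_{w_0\la_2},b_2^\vee}.
\]
Put $\xi=b_1^\vee\otimes\eta_{w_0\la_2}$ and $\eta=\eta_{\la_1}\otimes b_2^\vee$. Their weights are $\mu=w_0\la+\beta$ and $\nu=\la-\gamma$. Multiplying the two identities and using \eqref{eq:Dcomm} gives
\begin{equation}\label{eq:cell}
D_{\nu}\odot\Big(v^{\frac12(\beta,w_0\gamma)}\sfp(b)\sfq(b')\Big)=v^{N(\la,\mu,\nu)}c_{\xi,\eta}.
\end{equation}
This element lies in $\cZ\bB$ by (F2) and (F3).

Decompose $V(\la_1)\otimes V(\la_2)$ into simple modules $V(\kappa)$, compatibly with the crystal lattices at $v=\infty$. For $x\in\U^-$ and $y\in\U^+$, we have
\begin{align*}
(\eta,x(\eta_{\la_1}\otimes\eta_{\la_2}))&=(b_2^\vee,x\eta_{\la_2}),\\
(\xi,y(\eta_{w_0\la_1}\otimes\eta_{w_0\la_2}))&=(b_1^\vee,y\eta_{w_0\la_1}).
\end{align*}
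So the $V(\la)$-component of $c_{\xi,\eta}$ is $c_{b_3^\vee,b_4^\vee}$ for some $b_3,b_4\in B(\la)$. The vector $\eta$ lies in the crystal lattice, and $(\xi,-)$ is $\A$-valued on that lattice. Hence each other component is an $\A$-combination of coefficients $c_{b_5^\vee,b_6^\vee}$ of some $V(\kappa)$ with $\kappa<\la$. For such $\kappa$ we have $N(\la,\mu,\nu)<N(\kappa,\mu,\nu)$. By (F2), the element \eqref{eq:cell} is congruent to an element of $\bB$ modulo $v^{-1/2}\A\bB\cap\cZ\bB=\cZ_-\bB$. Now apply $D_{-\nu}\odot-$.
\end{proof}

\section{The star product and its dual canonical basis}\label{sec:star}

In this section, $\tau$ is a diagram involution and $J$ is any $\tau$-stable subset of $\I$. We construct the dual canonical basis of $\cA_J^\imath$ and identify it geometrically.

\textbf{From now on, $\cO$, $\cO_J$, $\cA_J$, $\cB$, $\cB_J$, $\cN$ and their bases are replaced by their parts with bidegrees in the root lattice $\Z\I$.}

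\subsection{The product and the bar involution}

Let $\varphi$ be the Hopf pairing on $\cB$ determined by
\begin{gather*}
\varphi(xx',y)=\varphi(x,y_1)\varphi(x',y_2),\qquad \varphi(x,yy')=\varphi(x_1,y)\varphi(x_2,y'),\\
\varphi(z_\la,z_\mu)=v^{(\la,\tau\mu)},\quad \varphi(e_i,e_k)=\delta_{k,\tau i}(v_i-v_i^{-1}),\quad\varphi(e_i,z_\la)=\varphi(z_\la,e_i)=0 .
\end{gather*}
Up to units of $\cZ$, its values on $\bB_\ff$ are the coefficients of $\Theta$ in the canonical basis. These lie in $\cZ$ because the type is finite \cite[24.1.6]{Lus93}.

For $a,b\in\cA_J$, define
\[
a*b=\varphi(a_{-1},b_1)\,a_0b_0,\qquad \Gamma(a)=\varphi(a_{-1},a_1)\,a_0,\qquad\psi=\Gamma\circ\sigma .
\]
We write $\cA_J^\imath$, $\cO_J^\imath$ and $\cO^\imath$ for the spaces $\cA_J$, $\cO_J$ and $\cO$ with the product $*$. The algebra $\cA^\imath_\emptyset$ is the $\imath$Hopf algebra of \cite{C25}, and $\cO^\imath$ is a form of the twisted reflection equation algebra; compare \cite{KS09}.

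\begin{lemma}\label{lem:star}
The product $*$ is associative, and $\psi$ is a bar involution for it. Both preserve $\cZ\bB_J$, and both respect the grading by the \emph{total degree} $\mu+\tau\nu$.
\end{lemma}

\begin{proof}
Both $(a*b)*c$ and $a*(b*c)$ equal $\varphi(a_{-2},b_1)\varphi(a_{-1},c_1)\varphi(b_{-1},c_2)\,a_0b_0c_0$.

Put $\varphi'(x,y)=\overline{\varphi(\sigma x,\sigma y)}$. Then $\varphi'(x,y)=\varphi(S^{-1}x,y)$, where $S$ is the antipode, since both sides obey the same multiplication rules and agree on generators. Writing $\epsilon$ for the counit, we obtain
\begin{equation}\label{eq:inv}
\varphi'(x_1,y_2)\varphi(x_2,y_1)=\epsilon(x)\epsilon(y).
\end{equation}
As $\sigma\Gamma\sigma(a)=\varphi'(a_{-1},a_1)a_0$, this gives $\psi^2=1$. Next, $\sigma(\sigma b*\sigma a)=\varphi'(b_{-1},a_1)a_0b_0$. Applying $\Gamma$ yields
\[
\psi(\sigma b*\sigma a)=\varphi'(b_{-3},a_3)\varphi(b_{-2},a_2)\,\varphi(a_{-2},a_1)\varphi(a_{-1},b_1)\varphi(b_{-1},b_2)\,a_0b_0 .
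\]
The first two factors cancel by \eqref{eq:inv}. What remains is $\Gamma(a)*\Gamma(b)=\psi(\sigma a)*\psi(\sigma b)$.

Integrality follows from (F3) and the integrality of $\varphi$. Each contraction by $\varphi$ lowers a left degree by some $\gamma\in\N\I$ and raises a right degree by $\tau\gamma$, so it preserves the total degree.
\end{proof}

For $\la\in\Z\I$, put $\D_\la=v^{\frac12(w\la,\tau\la)}D_\la$. The elements $\D_\la$, $p_i$ and $q_j$ are fixed by $\psi$. By \eqref{eq:Dcomm}, for $a$ of total degree $\zeta$,
\begin{equation}\label{eq:DD}
\D_\la*\D_{\la'}=\D_{\la+\la'},\qquad \D_\la*a=v^{(w\la-\tau\la,\zeta)}a*\D_\la .
\end{equation}
If $a$ has right degree $0$, and $a'\otimes e_{\tau i}$ is the component of its right coaction in $\cA_J\otimes e_{\tau i}$, then \eqref{eq:coact} gives
\begin{equation}\label{eq:pstar}
p_i*a=p_ia+(v_i-v_i^{-1})a',\qquad q_j*a=q_ja,\qquad D_\la*a=D_\la a .
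\end{equation}

\subsection{The basis}

For $b\in\bB_J$ of bidegree $(\mu,\nu)$, put $\hat b=v^{\frac12(\mu,\tau\nu)}b$.

\begin{theorem}\label{thm:basis}
For each $b\in\bB_J$ there is a unique $\psi$-invariant element $C_b\in\hat b+\sum_{b'}\cZ_-\hat b'$. These elements form a basis of $\cZ\bB_J$, and $\D_\la\diamond C_b=C_{D_\la\odot b}$. The subalgebra $\cO_J^\imath$ is spanned by the $C_b$ with $b\in\cO_J$. The quotient map $\cO^\imath\to\cO_J^\imath$ sends $C_b$ to $0$ if it kills $b$, and otherwise to the basis element indexed by the image of $b$.
\end{theorem}

\begin{proof}
The element $\psi(\hat b)-\hat b$ is a $\cZ$-combination of elements $\hat b'$ of larger right degree. So uniqueness follows from (U1). By (F3), the space $\cO$ is a union of finite-dimensional $\psi$-stable subspaces spanned by parts of $\bB$. Lusztig's lemma \cite[24.2.1]{Lus93} therefore gives the basis $\{C_b\}$ of $\cO^\imath$. The quotient map commutes with $\psi$, so Proposition \ref{prop:minor} and (U1) give the claims for $\cO_J^\imath$. By (U2), the operator $\D_\la\diamond-$ sends $\hat b$ to $\widehat{D_\la\odot b}$. This extends the basis to $\cA_J^\imath$ and proves the remaining claim.
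\end{proof}

\subsection{Comparison with perverse sheaves}

Assume now that $\I$ is of type ADE. Let $\omega=-w_0$ be the opposition involution, acting on $\I$ and on $\ff$, and put $\theta=\omega\tau$. We consider two situations.

\smallskip
(a) \emph{There is a $\tau$-stable orientation $Q$, and $J=\emptyset$.} Let $\bR=\bR(Q,\tau)$. Put $\Xi(\K_i)=\D_{\alpha_{\tau i}}$, and $\Xi(y)=y$ for $y\in\ff$.

\smallskip
(b) \emph{There is a $\theta$-stable orientation $Q$, and $J=\I$.} Let $Q'$ be a second copy of $Q$, and define an automorphism of $Q\sqcup Q'$ by $\varrho(i)=(\theta i)'$ and $\varrho(i')=i$. Let $\bR=\bR(Q\sqcup Q',\varrho)^\star$ be the quantum Grothendieck ring with the twisted product
\[
a\star a'=v^{\frac12((\beta,\gamma')-(\beta',\gamma))}\,a*a',\qquad \deg a=(\beta,\beta'),\quad\deg a'=(\gamma,\gamma').
\]
The twist is skew-symmetric, so it changes neither the bar involution nor $\diamond$. For $y,y'\in\ff$ of degrees $\beta,\beta'$, put
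\[
\Xi(\K_i)=\D_{\alpha_{\tau i}},\qquad\Xi(\K_{i'})=1,\qquad \Xi(y\otimes y')=v^{-\frac12(\beta,\beta')}\sfp(y)\sfq(\omega y').
\]

In both cases we extend $\Xi$ to a linear map $\bR\to\cA_J^\imath$ by the rule $\Xi(\K\diamond a)=\Xi(\K)\diamond\Xi(a)$, for the Cartan generators $\K$.

\begin{theorem}\label{thm:geom}
In cases {\rm(a)} and {\rm(b)}, the map $\Xi$ is an algebra homomorphism, and it is injective in each degree. It sends every $L_O$ to some $C_b$, and every $C_b$ has the form $\D_\la\diamond\Xi(L_O)$.
\end{theorem}

\begin{proof}
In case (a), formulas \eqref{eq:R1} and \eqref{eq:R2} agree with \eqref{eq:DD} and \eqref{eq:pstar}, because $D_{\alpha_{\tau i}}=v^{-\delta_{i,\tau i}}\D_{\alpha_{\tau i}}$. So $\Xi$ is a homomorphism.

In case (b), let $a$ have degree $(\gamma,\gamma')$. Then $\Xi(a)$ has total degree $\gamma-\gamma'$. By \eqref{eq:R1}, the $\K_{i'}$ are central for $\star$, and
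\[
\K_i\star a=v^{-(\alpha_i+\alpha_{\theta i},\gamma-\gamma')}a\star\K_i .
\]
This agrees with \eqref{eq:DD}. So $\Xi$ respects multiplication by the Cartan generators on both sides. Next, \eqref{eq:R2} becomes
\begin{align*}
e_i\star(y\otimes y')&=v^{\frac12(\alpha_i,\beta')}e_iy\otimes y'+(v-v^{-1})v^{\frac12(\alpha_i+\beta,\alpha_{\theta i})}\,\K_i\star(y\otimes\partial_{\theta i}y'),\\
e_{i'}\star(y\otimes y')&=v^{-\frac12(\alpha_i,\beta)}y\otimes e_iy'+(1-v^{-2})v^{-\frac12(\alpha_i,\beta')}\,\K_{i'}\star(\partial_iy\otimes y').
\end{align*}
On the other side, put $m=\sfp(y)\sfq(\omega y')$. Formula \eqref{eq:pstar} and Lemma \ref{lem:boson} give
\begin{align*}
p_i*m&=\sfp(e_iy)\sfq(\omega y')+(v-v^{-1})v^{(\beta+\frac12\alpha_i,\alpha_{\theta i})}\,\D_{\alpha_{\tau i}}*\big(\sfp(y)\sfq(\omega\partial_{\theta i}y')\big),\\
q_{\omega i}*m&=v^{-(\alpha_i,\beta)}\sfp(y)\sfq(\omega(e_iy'))+(1-v^{-2})\,\sfp(\partial_iy)\sfq(\omega y').
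\end{align*}
Applying $\Xi$ to the right sides of the first pair gives $v^{-\frac12(\beta,\beta')}$ times the right sides of the second pair. Since $\Xi(e_i)=p_i$ and $\Xi(e_{i'})=q_{\omega i}$, the map $\Xi$ respects left multiplication by all generators. Hence it is a homomorphism.

In both cases $\Xi$ sends the generators to $\psi$-invariant elements, so it intertwines the bar involutions. Each $\Xi(b_H)$ has right degree $0$ and is congruent to some $\hat b$ modulo $\sum\cZ_-\hat b'$. This is clear in case (a), and it is Proposition \ref{prop:cell} in case (b). By \eqref{eq:R3} and Theorem \ref{thm:basis}, each $\Xi(L_O)$ is therefore one of the $C_b$.

By Lemma \ref{lem:PBW}, the elements $\D_\la\diamond\Xi(b_H)$ form a basis of $\cA_J^\imath$. This gives injectivity in each degree, since in case (b) the degree then determines the exponents of the $\K_{i'}$. It also shows that the elements $\D_\la\diamond\Xi(L_O)$ span $\cA_J^\imath$, so they exhaust the basis $\{C_b\}$.
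\end{proof}

\begin{corollary}\label{cor:pos}
Suppose that there is a $\theta$-stable orientation and $J$ is any $\tau$-stable subset, or that there is a $\tau$-stable orientation and $J=\emptyset$. Then every nonzero structure constant of the basis $\{C_b\}$ of $\cA_J^\imath$ has the form $v^{n/2}m^O_{O',O''}$ with $n\in\Z$.
\end{corollary}

\begin{proof}
In cases (a) and (b), this follows from Theorem \ref{thm:geom} and \eqref{eq:Rprod}. By Theorem \ref{thm:basis}, the property passes from $\cA_\I^\imath$ to its subalgebra $\cO^\imath$, then to the quotient $\cO_J^\imath$, and then to the localization $\cA_J^\imath$.
\end{proof}

\begin{example}[Type $\mathrm{AIII}_2$]
Let $\I=\{1,2\}$, $\tau1=2$ and $J=\emptyset$. No orientation is $\tau$-stable, but $\theta=1$. Write $e_1e_2=v^{1/2}b_{12}+v^{-1/2}b_{21}$ with $b_{12},b_{21}\in\bB_\ff$. Then $C_{b_{12}}=b_{12}-v^{-1}\D_{\alpha_2}$ and $C_{b_{21}}=b_{21}-v^{-1}\D_{\alpha_1}$, and
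\[
e_1*e_2=v^{3/2}\D_{\alpha_2}+v^{1/2}C_{b_{12}}+v^{-1/2}C_{b_{21}}+v^{-3/2}\D_{\alpha_1}.
\]
\end{example}

\section{Geometric realization of $\imath$quantum groups}\label{sec:main}

In this section, we embed $\cA_J^\imath$ in $\tUi$ and deduce Theorems B and C.

\subsection{The $\imath$quantum groups}

Let $(\I,J,\tau)$ be a Satake diagram of finite type. Thus $w\alpha_j=-\alpha_{\tau j}$ for $j\in J$, and $\alpha_i(\rho_J^\vee)\in\Z$ whenever $i=\tau i\notin J$, where $\rho_J^\vee$ is the half sum of the positive coroots of $J$.

The Drinfeld double $\tU$ has generators $E_i$, $F_i$ and commuting invertible group-like generators $K_i$, $K_i'$. Conjugation by $K_i$, and also by $K_i'^{-1}$, multiplies $E_k$ by $v^{(\alpha_i,\alpha_k)}$ and $F_k$ by $v^{-(\alpha_i,\alpha_k)}$. The quantum Serre relations hold, and
\[
[E_i,F_k]=\delta_{ik}\frac{K_i-K_i'}{v_i-v_i^{-1}},\quad \Delta E_i=E_i\otimes1+K_i\otimes E_i,\quad\Delta F_i=F_i\otimes K_i'+1\otimes F_i .
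\]
Let $T_w$ be Lusztig's braid operator $T''_{w,1}$. Put
\[
B_j=F_j\quad(j\in J),\qquad B_i=F_i+T_w(E_{\tau i})K_i',\quad \tilde k_i=K_iK'_{\tau i}\quad(i\notin J).
\]
Let $\T$ be the group generated by the $\tilde k_i$ ($i\notin J$) and the $K_j,K_j'$ ($j\in J$). The universal $\imath$quantum group $\tUi$ is generated by $\T$, the $B_i$ ($i\in\I$) and the $E_j$ ($j\in J$) \cite{LW22,WZ23}. Let $\tU_J$ be the Drinfeld double of type $J$.

Fix a set $\mathcal J$ of words $\mathbf i=i_1\cdots i_m$ such that the monomials $e_{i_1}\cdots e_{i_m}$ form a basis of $\ff$, and put $B_{\mathbf i}=B_{i_1}\cdots B_{i_m}$. We use the Letzter--Kolb basis theorem \cite{Let99}, \cite[Proposition 6.2]{Ko14}, in its universal form \cite[\S2]{WZ23}:
\begin{equation}\label{eq:LK}
\tUi=\bigoplus_{\mathbf i\in\mathcal J}B_{\mathbf i}\,\tU_J^+\,\F[\T].
\end{equation}

\subsection{A coaction}

Define algebra maps $\ell^\pm:\cB\to\tU$ by
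\[
\ell^+(e_i)=-(v_i-v_i^{-1})^2E_{\tau i},\quad\ell^+(z_\la)=K_{\tau\la},\qquad\ell^-(e_i)=F_i,\quad\ell^-(z_\la)=K'_\la .
\]
The map $\ell^+$ preserves the coproduct, and $\ell^-$ reverses it. The map $x\otimes y\mapsto\ell^+(x)\ell^-(y)$ is a bijection from $\cB\otimes\cB$ to $\tU$.

\begin{lemma}
The formula $\delta(a)=a_0\otimes\ell^+(a_1)\ell^-(a_{-1})$ makes $\cA_J^\imath$ a right $\tU$-comodule algebra.
\end{lemma}

\begin{proof}
Coassociativity follows from the behaviour of $\ell^\pm$ under the coproduct. After expanding both sides, the equality $\delta(a*b)=\delta(a)\delta(b)$ reduces to
\[
\varphi(x_1,y_2)\,\ell^+(y_1)\ell^-(x_2)=\varphi(x_2,y_1)\,\ell^-(x_1)\ell^+(y_2)\qquad(x,y\in\cB).
\]
This identity is preserved by products in $x$ and in $y$. For generators $x$ and $y$, it is a defining relation of $\tU$.
\end{proof}

Write the right coaction of $p_i$ as $p_i\otimes1+Y_i$. The two coactions commute, so \eqref{eq:coact} gives $Y_i\in\cN\otimes\ff$. Hence $\cC=\cN\oplus\bigoplus_i\F p_i$ is a subcomodule for $\delta$. We have $Y_j=0$ for $j\in J$. For $i\notin J$, let $\D_{w\alpha_i}\otimes X_i$ be the component of $Y_i$ whose first factor has bidegree $(\alpha_i,w\alpha_i)$. Then $X_i\in\ff$ has degree $w\alpha_i$.

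\begin{lemma}\label{lem:X}
For $i\notin J$, we have $\ell^+(X_i)=\gamma_iT_w(E_{\tau i})$ with $\gamma_i\in\F^\times$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:PBW}, the element $p_i$ is not right invariant, so $Y_i\ne0$. The first factors of $Y_i$ span a right subcomodule of $\cN$ of left degree $\alpha_i$. A vector of maximal right degree in it is invariant on both sides, so it is a multiple of $D_{w\alpha_i}$. Thus $X_i\ne0$.

For $j\in J$, the element $Y_i$ has no component in $\cN\otimes e_j$. By coassociativity, $\partial_jX_i=0$. The space of elements of degree $w\alpha_i$ killed by all these $\partial_j$ is dual to the part of degree $w\alpha_i$ of $\ff/\sum_{j\in J}\ff e_j$. That part is spanned by elements of $\ff_Je_i$. By the Serre relations, it is a quotient of the lowest weight space of the simple $\U_L$-module of highest weight $-\alpha_i$. So its dimension is at most $1$. Under $e_k\mapsto E_k$, the element $T_w(E_i)$ lies in the same space, because $T_j^{-1}T_w(E_i)\in\U^+$ for $j\in J$ \cite[38.1.6, 40.1.2]{Lus93}. The claim follows.
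\end{proof}

Let $\chi:\Z\I\to\F^\times$ be the character with $\chi(\alpha_j)=1$ for $j\in J$ and $\chi(\alpha_i)=\gamma_i^{-1}$ for $i\notin J$. Define a functional on $\cC$, again called $\chi$, by $\chi(p_i)=0$ and $\chi(\sfq(y)\D_\la)=\epsilon(y)\chi(\la)$ for $y\in\ff_J$. On homogeneous elements of $\cN$, the product $*$ is the usual product times a power of $v$. So $\chi$ is a character of $(\cN,*)$. Therefore
\[
\Phi=(\chi\otimes1)\delta:\cC\longrightarrow\tU
\]
is a comodule map that is multiplicative on $\cN$. By \eqref{eq:coact} and Lemma \ref{lem:X},
\begin{equation}\label{eq:Phi}
\begin{gathered}
\Phi(p_i)=B_i,\qquad \Phi(\D_\la)=\chi(\la)K_{\tau\la}K'_{w\la},\\
\Phi(q_j)=-v_j(v_j-v_j^{-1})^2E_{\tau j}K_{\tau j}'^{-1}.
\end{gathered}
\end{equation}

\subsection{The embedding}

The next theorem is a coordinate ring version of the star product descriptions in \cite{KY20,KY26,C25}. Its proof adapts the use of the coproduct by Letzter and Kolb to control relations \cite[\S7]{Ko14}.

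\begin{theorem}\label{thm:iso}
The map $\Phi$ extends to an injective algebra homomorphism $\cA_J^\imath\to\tUi$, and $\tUi=\bigoplus_{\beta\in\Z J}K'_\beta\,\Phi(\cA_J^\imath)$.
\end{theorem}

\begin{proof}
Let $\cG\subset\cA_J^\imath\times\tU$ be the subalgebra generated by the graph of $\Phi$. Let $\cG_n$ be spanned by the products of generators involving at most $n$ factors $(p_i,B_i)$ with $i\notin J$. Each $\cG_n$ is a subcomodule for the coaction $(\delta,\Delta)$. We claim that $(a,0)\in\cG_n$ implies $a=0$.

\emph{Step 1: the case $n=0$.} For $i,j\in J$, Lemma \ref{lem:boson} and \eqref{eq:pstar} give
\[
q_j*p_i-v^{-(\alpha_{\tau j},\alpha_i)}p_i*q_j=\delta_{i,\tau j}(1-v_j^{-2})(1-\D_{\alpha_j}).
\]
The images \eqref{eq:Phi} satisfy the same relation, and also the commutation relation \eqref{eq:DD} between $\D_\la$ and $p_i$. On $\sfp(\ff_J)$, the product $*$ is the usual one. So $\cG_0$ is spanned by the pairs $(\sfp(y)*m,\ \ell^-(y)\Phi(m))$, with $y$ and $m$ running over bases of $\ff_J$ and $\cN$. Their second entries are linearly independent by the triangular decomposition. This proves the claim for $n=0$.

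\emph{Step 2: induction.} Let $n\ge1$ and $(a,0)\in\cG_n$. Let $\mathcal Y_n$ be the sum of the spaces $\tU_J\F[\T]K'_\la$, over all $\la\in\N(\I\setminus J)$ of height $n$. This is a subcoalgebra of $\tU$ that contains no element of $\T$. The coaction maps $\cG_0$ into $\cG_0\otimes\tU_J\F[\T]$. For $i\notin J$, it maps $(p_i,B_i)$ into $(p_i,B_i)\otimes K_i'+\cG_0\otimes\tU$. Hence it maps $\cG_n$ into $\cG_n\otimes\mathcal Y_n+\cG_{n-1}\otimes\tU$.

Contract the coaction of $(a,0)$ with any functional vanishing on $\mathcal Y_n$. The result has the form $(a',0)\in\cG_{n-1}$, so it is zero by induction. Therefore $\delta(a)\in\cA_J^\imath\otimes\mathcal Y_n$, and the subcomodule $S$ generated by $a$ satisfies $\delta(S)\subset S\otimes\mathcal Y_n$. Since $\cB\otimes\cB\cong\tU$, the space $S$ is a finite-dimensional $\cB$-subbicomodule. If $a\neq0$, take a nonzero vector in $S$ of bidegree $(\mu,\nu)$ with $\mu-\nu$ of minimal height. It is invariant on both sides, so it is a multiple of some $D_\la$. But $\delta(D_\la)\in D_\la\otimes\T$, a contradiction. The claim follows.

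\emph{Step 3: conclusion.} Let $\U^\natural\subset\tUi$ be the subalgebra generated by the elements \eqref{eq:Phi}. By the claim, $\cG$ is the graph of a homomorphism $\Psi:\U^\natural\to\cA_J^\imath$, with $\Psi\Phi=1$ on $\cC$.

The group $\T$ is the direct product of $\{K_{\tau\la}K'_{w\la}\mid\la\in\Z\I\}$ and $\{K'_\beta\mid\beta\in\Z J\}$. So $\tU_J^+\F[\T]=\bigoplus_\beta\Phi(\cN)K'_\beta$. Grade $\tU$ by giving $F_k$ degree $0$, and giving $E_k$, $K_k$, $K_k'$ degree $\alpha_k-w\tau\alpha_k$. Then $\U^\natural$ lies in degree $0$, while $K'_\beta$ has degree $2\beta$ for $\beta\in\Z J$. By \eqref{eq:LK},
\[
\U^\natural=\bigoplus_{\mathbf i\in\mathcal J}B_{\mathbf i}\Phi(\cN),\qquad\tUi=\bigoplus_{\beta\in\Z J}K'_\beta\U^\natural .
\]

Filter $\cA_J$ by the subspaces $\sfp(\ff_{\le r})\cN$, where $r$ bounds the height. Such a subspace consists of the elements whose left coaction lies in $\sum_\la\ff_{\le r}z_\la\otimes\cA_J$, so it is stable under the right coaction. For $a$ of right degree $\nu$, we have $p_i*a=v^{(\alpha_i,\tau\nu)}p_ia+\varphi(e_i,a_1)a_0$. Hence, for homogeneous $m\in\cN$, the leading term of $\Psi(B_{i_1}\cdots B_{i_r}\Phi(m))$ is a power of $v$ times $\sfp(e_{i_1}\cdots e_{i_r})m$. By Lemma \ref{lem:PBW}, the map $\Psi$ is bijective. Its inverse extends $\Phi$.
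\end{proof}

\subsection{The dual canonical basis of $\tUi$}

Let $\beta\in\Z J$, and let $a\in\cA_J^\imath$ have total degree $\zeta$. Then
\begin{equation}\label{eq:Kconj}
K'_\beta\Phi(a)=v^{(\beta,\zeta)}\Phi(a)K'_\beta,
\end{equation}
as one checks on the generators \eqref{eq:Phi}, using $w\tau\beta=-\beta$. So we may define
\[
\mathbf C^\imath=\{K'_\beta\diamond\Phi(C_b)\mid\beta\in\Z J,\ b\in\bB_J\}.
\]

\begin{theorem}\label{thm:main}
Let $(\I,J,\tau)$ be a Satake diagram of finite type.
\begin{enumerate}
\item The set $\mathbf C^\imath$ is a basis of $\tUi$. It is fixed by a bar involution, and its structure constants lie in $\cZ$. It contains the $B_i$ ($i\in\I$), the elements $-(v_j-v_j^{-1})^2E_j$ ($j\in J$), and a nonzero multiple of each element of $\T$.
\item If $\I$ is of type ADE, then every nonzero structure constant of $\mathbf C^\imath$ is a power of $v^{1/2}$ times a multiplicity $m^O_{O',O''}$ of Proposition \ref{prop:res}. In particular, all structure constants lie in $\N[v^{\pm1/2}]$.
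\end{enumerate}
\end{theorem}

\begin{proof}
(1) The set is a basis by Theorems \ref{thm:basis} and \ref{thm:iso}. By \eqref{eq:Kconj}, its structure constants are those of $\{C_b\}$ times powers of $v^{1/2}$, and the map $K'_\beta\Phi(a)\mapsto\Phi(\psi a)K'_\beta$ is a bar involution fixing it. The $\sigma$-invariant elements $p_i$ and $q_j$ lie in $\bB_J$, by the last part of (F2). They have right degree $0$ and are $\psi$-invariant, so they belong to $\{C_b\}$, as do the $\D_\la$. Now apply \eqref{eq:Phi}.

(2) All our constructions turn disjoint unions of Satake diagrams into tensor products. So we may assume that $\tau$ is transitive on the connected components of $\I$. If $\theta$ reverses no edge, there is a $\theta$-stable orientation, and Corollary \ref{cor:pos} applies.

Otherwise $\I$ is connected of type $A_{2r}$ and $\theta=\omega$, so $\tau=1$. The Satake conditions then say that no two black nodes are adjacent, and that each white node has an even number of black neighbours. If $J$ were nonempty, the colours would alternate with both ends black, and the rank would be odd. Hence $J=\emptyset$. Every orientation is $\tau$-stable, so Corollary \ref{cor:pos} applies again.
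\end{proof}

\begin{remark}
In \cite{LW21} the elements $\tilde k_i$ are not inverted. For $J=\emptyset$, that version of $\tUi$ is the image of $\bigoplus_{\la\in\N\I}\ff z_\la$. This subspace is $\psi$-stable and spanned by part of $\bB_\emptyset$, so it is spanned by part of $\{C_b\}$. Positivity therefore holds for that version too.
\end{remark}

\begin{remark}\label{rem:affine}
The direct analogue of Theorem \ref{thm:main} fails in affine type. The Drinfeld double of type $A_1^{(1)}$ is an $\imath$quantum group of diagonal type. In it, normalize $\mathsf E_i=-(v-v^{-1})^2E_i$ as above, and take the dual canonical basis elements
\[
X=\frac{v\mathsf E_0\mathsf E_1-v^{-1}\mathsf E_1\mathsf E_0}{v^2-v^{-2}},\qquad Y=\frac{vF_0F_1-v^{-1}F_1F_0}{v^2-v^{-2}}
\]
of its two halves. We have $[X,F_0]=(v^2-1)\mathsf E_1K_0'$ and $[X,F_1]=(v^{-2}-1)\mathsf E_0K_1$. Therefore
\[
XY-YX=-\frac{v-v^{-1}}{v+v^{-1}}\,(K_0K_1-K_0'K_1').
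\]
So no basis containing $X$, $Y$, $K_0K_1$ and $K_0'K_1'$ has structure constants in $\cZ$. Denominators of this kind already appear in \cite{BG17}.
\end{remark}

\end{document}
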